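# Induced Ramsey numbers of sparse graphs are polynomial with an absolute exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fox and Sudakov asked in 2007 whether the induced Ramsey number of an $n$-vertex graph of maximum degree $d$ is at most a polynomial in $n$ whose exponent does not depend on $d$. We prove that it is. For fixed $d$, any fixed number of colours and large $n$, the induced Ramsey number is at most $n^{36}$. For $d$-degenerate graphs it is at most $n^{110}$. We also prove an analogue for $k$-uniform hypergraphs, with an exponent depending only on $k$.

## 1. Introduction

The *induced Ramsey number* $r_{\rm ind}(H;q)$ is the least order of a graph $G$ such that every $q$-colouring of $E(G)$ contains a monochromatic copy of $H$ that is induced in $G$. The definition for $k$-uniform hypergraphs ($k$-graphs) is the same.

For general graphs, Aragão, Campos, Dahia, Filipe and Marciano [3] recently proved Erdős's conjectured exponential bound, and Nenadov [21] proved its off-diagonal counterpart. Sparse graphs are much less well understood. Their ordinary Ramsey numbers are linear, by Chvátal, Rödl, Szemerédi and Trotter [5] for bounded degree and by Lee [18] for bounded degeneracy. For induced Ramsey numbers of $n$-vertex graphs, the following was known.

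* Łuczak and Rödl [19] proved Trotter's conjecture that $r_{\rm ind}(H;2)\le n^{c(d)}$ for maximum degree $d$. Their $c(d)$ is of tower type.
* Fox and Sudakov [11] proved $r_{\rm ind}(H;2)\le n^{O(d\log\chi)}$ for $d$-degenerate graphs of chromatic number $\chi$.
* Conlon, Fox and Zhao [7] proved $r_{\rm ind}(H;q)=O_{d,q}(n^{2d+8})$ for maximum degree $d$.
* Linear bounds hold for cycles [15], bounded-degree trees [13], and graphs of bounded degree and bounded treewidth [16].

To my knowledge, the second and third bounds are the best previous ones for their classes. In the concluding remarks of [11], Fox and Sudakov asked whether the exponent can be made independent of the maximum degree; see also the survey [6]. We answer this question, for any number of colours and for all degenerate graphs.

**Theorem 1.** *Fix $d,q\ge1$. If $n$ is sufficiently large and $H$ is an $n$-vertex graph, then*

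1. *$r_{\rm ind}(H;q)\le n^{36}$ if $H$ has maximum degree at most $d$;*
2. *$r_{\rm ind}(H;q)\le n^{110}$ if $H$ is $d$-degenerate.*

This follows from a density theorem.

**Theorem 2.** *Fix $d\ge1$, $\chi\ge2$ and $\delta>0$, and let $n$ be sufficiently large. For every $d$-degenerate, $\chi$-colourable graph $H$ on $n$ vertices there is a graph $G$ with $N\le n^{110}$ vertices and $(1-o(1))\binom N2$ edges with the following property. Every subgraph of $G$ with at least $\delta N^\chi$ copies of $K_\chi$ contains a copy of $H$ that is induced in $G$. If $H$ has maximum degree at most $d$, one can take $N\le n^{36}$.*

The *skeleton* of a $k$-graph is the graph joining two vertices when they lie in a common edge. Hypergraphs whose skeleton has bounded degeneracy have linear ordinary Ramsey numbers [10]. I know of no previous polynomial bound on their induced Ramsey numbers for $k\ge3$, even under a maximum degree assumption.

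**Theorem 3.** *For each $k\ge2$ there is $C_k=k^{O(k)}$ with the following property. For fixed $d,q$ and sufficiently large $n$, every $n$-vertex $k$-graph $H$ with $d$-degenerate skeleton satisfies $r_{\rm ind}(H;q)\le n^{C_k}$.*

The exponents are not optimised. Whether bounded-degree graphs have linear induced Ramsey numbers is not settled here. For degenerate graphs a linear bound is false, already for trees [11].

### The method

The hosts in [7, 11] contain *every* $n$-vertex graph of maximum degree $d$ as an induced subgraph. For $d\ge 2$ there are $n^{(d/2-o(1))n}$ such labelled graphs, so a host of this kind needs $n^{d/2-o(1)}$ vertices. Our host must therefore depend on $H$.

We construct random labels $X_v$, $v\in V(H)$, of $O(\log n)$ bits each, with an absolute implied constant. Adjacent vertices get independent labels. For non-adjacent vertices, only a polynomially small fraction of label pairs can occur. The host is the complete graph on all labels, minus the pairs that can occur on a non-edge of $H$ after a small amount of noise is added. Every noisy outcome of $X$ then sends non-edges to non-edges. We show that the noise gives enough freedom to send all the edges into one colour.

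Several ideas have precedents. Nearly complete graphs built from large induced matchings are due to Alon, Moitra and Sudakov [1]. Our labels resemble private simultaneous messages protocols [9]. Lemma 5 was suggested by amortised conditional disclosure of secrets [2], and the symmetrisation in Proposition 6 by Blom's key distribution scheme [4]. The noise comes from a small-bias set [20], and Lemma 8 is in the spirit of [14]. Lemma 9 is a form of dependent random choice (see [12], and compare [8, 10, 17]). We combine it with a random greedy embedding, as in [18].

All proofs are given in full. From now on, implied constants may depend on the fixed parameters, but not on $n$.

## 2. Encodings

A *face* of a $k$-graph $H$ is a vertex set that has size at most one or is contained in an edge. Put $\Omega=\mathbb F_2^m$ and $N=2^m$. For a vector $x=(x_v)$, write $x_f=(x_v)_{v\in f}$.

An *encoding* of $H$ in $\Omega$ is a random vector $X\in\Omega^{V(H)}$ such that $X_f$ is uniform on $\Omega^f$ for every face $f$. For any vertex set $f$, put
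$$\rho(f)=|\operatorname{supp}X_f|/N^{|f|}.$$
We want $\rho$ to be small on non-edges. The next lemma shows that it suffices to find subspaces with many more linear relations on non-edges than on edges.

**Lemma 4.** *Let $W_v$, $v\in V(H)$, be subspaces of a finite $\mathbb F_2$-vector space, each of dimension at most $m$. Put*
$$\operatorname{Rel}(f)=\Big\{(w_v)\in\prod_{v\in f}W_v:\ \sum_{v\in f}w_v=0\Big\},\qquad \Sigma=1+\sum_{e\in E(H)}\big(|\operatorname{Rel}(e)|-1\big).$$
*Then $H$ has an encoding in $\mathbb F_2^m$ with $\rho(f)\le 2\Sigma/|\operatorname{Rel}(f)|$ for every $f$.*

*Proof.* Choose an integer $z\ge0$ with $\Sigma\le2^z<2\Sigma$. Take independent uniformly random linear maps $\Lambda_v:W_v\to\mathbb F_2^z$, and replace $W_v$ by $\{(w,\Lambda_vw):w\in W_v\}$.

A relation $(w_v)$ survives exactly when $\sum\Lambda_vw_v=0$. Hence each relation space shrinks by a factor of at most $2^z$. A nonzero relation survives with probability $2^{-z}$. Since $(\Sigma-1)2^{-z}<1$, we can fix the maps so that no edge, and hence no face, has a nonzero relation.

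Enlarge each subspace to dimension exactly $m$ using new coordinates private to its vertex. This creates no relations. Call the resulting subspaces $W'_v$ and their relation spaces $\operatorname{Rel}'(f)$.

Choose one uniformly random linear functional on the ambient space, and let $X_v$ list its values on a fixed basis of $W'_v$. Then $X_f$ is uniform on a subspace of $\Omega^f$ of dimension
$$\dim\sum_{v\in f}W'_v=m|f|-\dim\operatorname{Rel}'(f).$$
So $X$ is an encoding, and $\rho(f)=1/|\operatorname{Rel}'(f)|\le2^z/|\operatorname{Rel}(f)|$. ∎

We now describe the basic construction. Let $\Gamma$ be the $\mathbb F_2$-space with basis $e_{j,0},e_{j,1}$, $j\in[t]$. For a string $b\in\{0,1\}^t$, put
$$B(b)=\operatorname{span}\{e_{j,b(j)}:j\in[t]\}.$$
Given a partition $\mathcal P$ of $[t]$, call $(j,j')$ a *link* if $j<j'$ are consecutive elements of one cell. Put
$$A(\mathcal P)=\operatorname{span}\{e_{j,0}+e_{j',1}:(j,j')\text{ is a link}\},\qquad c(\mathcal P,b)=\dim\big(A(\mathcal P)\cap B(b)\big).$$
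Both $A(\mathcal P)$ and $B(b)$ have dimension at most $t$.

**Lemma 5.** *Let $\mathcal P$ have at most $P$ cells.*

1. *If $b$ is constant on each cell, then $c(\mathcal P,b)=0$.*
2. *If $b$ is uniformly random and $1/3\le x\le3$, then*
$$\mathbb E\,x^{c(\mathcal P,b)}=O_P\Big(\Big(\frac{1+\sqrt x}2\Big)^t\Big).$$

*Proof.* The generators of $A(\mathcal P)$ have disjoint supports, and $B(b)$ is a coordinate subspace. So $c(\mathcal P,b)$ counts the links with $b(j)=0$ and $b(j')=1$. This proves (1).

The links form at most $P$ disjoint paths, and there are between $t-P$ and $t$ links. For uniform $b$, the events $b(j)\ne b(j')$ are therefore independent, each with probability $1/2$. Let $c^*$ be the number that occur. Changes from $0$ to $1$ and from $1$ to $0$ alternate along each path, so $|c(\mathcal P,b)-c^*/2|\le P/2$. This proves (2). ∎

The number of cells affects only the constant factor in (2), and not the exponential rate. This is why our exponents do not depend on $d$.

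For a list $\mathbf b$ of strings, let $\mathcal P(\mathbf b)$ be the coarsest partition of $[t]$ on whose cells all the strings are constant. A list of $D$ strings gives at most $2^D$ cells.

**Proposition 6.** *Let $H$ be a $d$-degenerate graph on $n$ vertices, and let $t=\lceil27.4\log_2n\rceil$. Then $H$ has an encoding in $\mathbb F_2^{4t}$ with*
$$\sum_{uv\notin E(H)}\rho(\{u,v\})=O_d(n^{-2.06}),$$
*where the sum is over pairs of distinct vertices. If $H$ has maximum degree at most $d$, the same holds with $t=\lceil8.9\log_2n\rceil$.*

*Proof.* In the degenerate case, order the vertices so that each has at most $d$ earlier neighbours, and let $I_u$ be the set of earlier neighbours of $u$. In the bounded-degree case, let $I_u$ be the set of all neighbours of $u$. Choose independent uniform strings $b_v\in\{0,1\}^t$, and put
$$A_u=A\big(\mathcal P((b_v)_{v\in I_u})\big),\qquad B_u=B(b_u),\qquad c_{uv}=\dim(A_u\cap B_v).$$
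By Lemma 5, $c_{uv}=0$ whenever $v\in I_u$.

*Combining $A_u$ and $B_u$.* Identify $\Gamma$, as an $\mathbb F_2$-space, with the field $\mathbb F$ of order $2^{2t}\ge n$. Choose distinct $\alpha_u\in\mathbb F$ and define
$$W_u=\big\{\big(x,\ y+z,\ y+\alpha_ux,\ \alpha_u(y+z)+\alpha_u^2x\big):\ x\in\mathbb F,\ y\in A_u,\ z\in B_u\big\}.$$
The parametrisation is injective and $\mathbb F_2$-linear, and $\dim W_u\le4t$.

Let $u\ne v$ and $\alpha=\alpha_u+\alpha_v\neq0$. Parameters $(x,y,z)$ for $u$ and $(x',y',z')$ for $v$ give the same vector exactly when
$$x=x',\qquad y+z=y'+z',\qquad y+y'=\alpha x,\qquad \alpha(y+z)=\alpha^2x.$$
These equations are equivalent to $y'=z$, $z'=y$ and $x=x'=(y+z)/\alpha$. So $W_u\cap W_v$ is parametrised by $y\in A_u\cap B_v$ and $z\in A_v\cap B_u$. Therefore
$$|\operatorname{Rel}(\{u,v\})|=|W_u\cap W_v|=2^{c_{uv}+c_{vu}}.$$

*Estimates.* Put
$$\mu_-=\frac{1+2^{-1/2}}2<2^{-0.2284},\qquad \mu_+=\frac{1+2^{1/2}}2<2^{0.2716}.$$
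For a non-edge $uv$, condition on all strings except $b_u$ and $b_v$. This fixes $A_u$ and $A_v$, and makes $c_{uv}$ and $c_{vu}$ independent. By Lemma 5, the sum
$$\Pi=\sum_{uv\notin E(H)}|\operatorname{Rel}(\{u,v\})|^{-1}$$
has expectation $O(n^2\mu_-^{2t})$.

In the bounded-degree case $\Sigma=1$. Since $2\cdot0.2284\cdot8.9>4.06$, some outcome has $\Sigma\Pi=O(n^{-2.06})$.

In the degenerate case, consider an edge $uv$ with $v$ earlier than $u$. Then $c_{uv}=0$, and $b_u$ is independent of $A_v$. There are at most $dn$ edges, so Lemma 5 gives $\mathbb E\Sigma=O(n\mu_+^t)$. By Markov's inequality, some outcome has both $\Sigma$ and $\Pi$ at most three times their expectations. For this outcome,
$$\Sigma\Pi=O\big(n^3\,2^{-0.1852t}\big)=O(n^{-2.06}),$$
since $0.1852\cdot27.4>5.06$.

In both cases Lemma 4 completes the proof. ∎

## 3. From encodings to host graphs

Throughout the rest of the paper,
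$$s=\big\lceil n^{1.02\cdot2^{k-2}}\big\rceil.$$
For Theorems 1 and 2, only the case $k=2$ of this section is needed.

**Proposition 7.** *Fix $k\ge2$, $d,\chi,C\ge1$ and $\delta>0$, and let $n$ be sufficiently large. Let $H$ be an $n$-vertex $k$-graph with $d$-degenerate skeleton, and let $\kappa:V(H)\to[\chi]$ be a proper colouring of the skeleton. Let $X$ be an encoding of $H$ in $\Omega$, where $2s^2\le N\le n^C$. Let $\mathcal N$ be a family of $k$-subsets of $V(H)$.*

*Then there is a $k$-graph $G$ on $\Omega$ with at most $s^kN^k\sum_{f\in\mathcal N}\rho(f)$ non-edges and the following property. For every $\mathcal K\subseteq\Omega^\chi$ with $|\mathcal K|\ge\delta N^\chi$, there is an injection $v\mapsto y_v$ from $V(H)$ to $\Omega$ such that:*

1. *for every face $f$, some member of $\mathcal K$ has $y_v$ in position $\kappa(v)$ for all $v\in f$;*
2. *every member of $\mathcal N$ is mapped to a non-edge of $G$.*

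We need two lemmas.

### 3.1 Adding noise

A nonempty set $S\subseteq\Omega$ is *$\lambda$-biased* if $|\mathbb E_{\sigma\in S}(-1)^{\zeta\cdot\sigma}|\le\lambda$ for all nonzero $\zeta\in\Omega$. For such a set and any $\phi:\Omega\to[0,1]$, Parseval's identity gives
$$\mathbb E_{a\in\Omega}\Big(\mathbb E_{\sigma\in S}\,\phi(a+\sigma)-\mathbb E_{y\in\Omega}\,\phi(y)\Big)^2\le\lambda^2.\tag{1}$$

In an encoding of a graph, $X_w$ is independent of each neighbouring label, but the neighbouring labels together may determine it. The next lemma shows that, once noise is added, independence on each face is enough.

**Lemma 8.** *Fix $d,j\ge1$. Let $S$ be $\lambda$-biased, where $0<\lambda\le1$, and put $\varepsilon_j=\lambda^{2^{2-j}}$. Let $|V|\le d$, and let $\mathcal F$ be a family of subsets of $V$ of size at most $j$. Let $X\in\Omega^V$ be random. Put $Y_v=X_v+\sigma_v$, where the $\sigma_v$ are uniform in $S$, and let $U$ be uniform on $\Omega^V$. The $\sigma_v$ and $U$ are independent of each other and of all other variables.*

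**(A$_j$)** *Suppose $X_f$ is uniform for every $f\in\mathcal F$. Then, for all functions $g_f:\Omega^f\to[0,1]$,*
$$\mathbb E\prod_{f\in\mathcal F}g_f(Y_f)=\mathbb E\prod_{f\in\mathcal F}g_f(U_f)+O_{d,j}(\varepsilon_j).$$

**(B$_j$)** *Suppose $X_*\in\Omega$ is uniform and $(X_f,X_*)$ is uniform for every $f\in\mathcal F$. Given functions $g_f:\Omega^f\times\Omega\to[0,1]$, put*
$$\phi_x(y)=\prod_{f\in\mathcal F}g_f(x_f,y),\qquad \Delta(x,a)=\mathbb E_{\sigma\in S}\,\phi_x(a+\sigma)-\mathbb E_{y\in\Omega}\,\phi_x(y).$$
*Then $\mathbb E\,\Delta(Y,X_*)^2=O_{d,j}(\varepsilon_j)$.*

*Proof.* We prove (A$_1$), and then (A$_j$) ⇒ (B$_j$) ⇒ (A$_{j+1}$).

*Proof of (A$_1$).* The empty set contributes a constant factor, which we ignore. For $\{v\}\in\mathcal F$, write
$$\mathbb E_{\sigma\in S}\,g_{\{v\}}(a+\sigma)=\beta_v+h_v(a),$$
where $\beta_v$ is the mean of $g_{\{v\}}$. Then $|h_v|\le1$ and $\mathbb Eh_v(X_v)=0$, and (1) gives $\mathbb Eh_v(X_v)^2\le\lambda^2$.

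Expand $\mathbb E\prod_v(\beta_v+h_v(X_v))$. The term $\prod_v\beta_v$ is the required main term. Terms with exactly one factor $h_v$ vanish. Every other term has absolute value at most $\lambda^2$, by Cauchy–Schwarz. The total error is at most $2^d\lambda^2=2^d\varepsilon_1$.

*(A$_j$) implies (B$_j$).* Let $\nu_a$ be the uniform probability measure on $a+S$ minus the uniform probability measure on $\Omega$. Then $\sum_y|\nu_a(y)|\le2$, and
$$\Delta(x,a)^2=\sum_{y,y'}\nu_a(y)\nu_a(y')\prod_{f\in\mathcal F}g_f(x_f,y)\,g_f(x_f,y').$$
Conditional on $X_*=a$, each $X_f$ is still uniform. Apply (A$_j$) under this conditioning, for each fixed $y,y'$, and then average over $a$. This gives
$$\mathbb E\,\Delta(Y,X_*)^2=\mathbb E\,\Delta(U,X_*)^2+O(\varepsilon_j).$$
Since $U$ is independent of $X_*$, inequality (1) bounds the first term on the right by $\lambda^2\le\varepsilon_j$.

*(B$_j$) implies (A$_{j+1}$).* Replace the variables $X_w$, one at a time, by fresh independent uniform variables. Each replacement preserves the hypothesis, and at the end $Y$ is uniform on $\Omega^V$.

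Consider the replacement of $X_w$. If $w$ lies in no member of $\mathcal F$, nothing changes. Otherwise, condition on the current $X$ and on all $\sigma_v$ with $v\ne w$. The factors not involving $w$ are then fixed numbers in $[0,1]$. Hence the overall expectation changes by at most $\mathbb E|\Delta(Y_{V\setminus\{w\}},X_w)|$, where $\Delta$ is formed from the factors involving $w$.

Apply (B$_j$) to the family $\{f\setminus\{w\}:w\in f\in\mathcal F\}$, with $X_*=X_w$. By Cauchy–Schwarz, the change is $O(\sqrt{\varepsilon_j})=O(\varepsilon_{j+1})$. There are at most $d$ replacements. ∎

### 3.2 Dependent random choice

A *partial tuple* is an element of $\Omega^I$ for some $I\subseteq[\chi]$. It *avoids* $i$ if $i\notin I$.

**Lemma 9.** *Fix $\chi,D,C\ge1$ and $\delta,\gamma>0$. Let $n$ be sufficiently large, $N\le n^C$ and $\theta=n^{-\gamma}$. For every $\mathcal K\subseteq\Omega^\chi$ with $|\mathcal K|\ge\delta N^\chi$, there is a family $\mathcal C$ of partial tuples such that:*

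1. *the empty tuple belongs to $\mathcal C$, and every member of $\mathcal C$ extends to a member of $\mathcal K$;*
2. *if $x^1,\dots,x^D\in\mathcal C$ (repetitions allowed) all avoid $i$, then there are at least $\theta N$ points $y$ such that inserting $y$ in position $i$ of each $x^l$ gives a member of $\mathcal C$.*

*Proof.* Fix an integer $h>C\chi D/\gamma$. For each $i\in[\chi]$, sample $h$ uniform points of $\Omega$, all independently, and let $Z_i$ be the set of these points. For a partial tuple $x$, let $Z_i^x=Z_i$ if $x$ avoids $i$, and $Z_i^x=Z_i\cup\{x_i\}$ otherwise. Define
$$\mathcal C=\{x:\ Z_1^x\times\dots\times Z_\chi^x\subseteq\mathcal K\}.$$
Every member of $\mathcal C$ extends to a member of $\mathcal K$. By Jensen's inequality, applied once in each coordinate, the empty tuple belongs to $\mathcal C$ with probability at least $\delta^{h^\chi}$. This is a positive constant.

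Now fix $i$ and arbitrary partial tuples $x^1,\dots,x^D$ avoiding $i$. Let $T$ be the set of $y$ such that, for every $l$,
$$Z_1^{x^l}\times\dots\times Z_{i-1}^{x^l}\times\{y\}\times Z_{i+1}^{x^l}\times\dots\times Z_\chi^{x^l}\subseteq\mathcal K.$$
The set $T$ does not depend on $Z_i$. If all $x^l$ belong to $\mathcal C$, then $Z_i\subseteq T$, and every $y\in T$ extends all the $x^l$ as in (2). So this list violates (2) only if $|T|<\theta N$ and $Z_i\subseteq T$. That has probability at most $\theta^h$.

Thus (2) fails with probability at most $\chi(N+1)^{\chi D}\theta^h=o(1)$. Some outcome therefore has both properties. ∎

### 3.3 Proof of Proposition 7

*The host.* Put $\lambda=\sqrt{4m/s}$, which is less than $1$ for large $n$. Sample $s$ independent uniform points of $\Omega$. Two of them coincide with probability at most $s^2/(2N)\le1/4$. By Hoeffding's inequality, the probability that some nontrivial character has sample mean of absolute value greater than $\lambda$ is at most $2^{m+1}e^{-2m}=o(1)$. Hence there is a $\lambda$-biased set $S$ of size $s$.

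Obtain $G$ from the complete $k$-graph on $\Omega$ by deleting every $k$-set of the form
$$\{a_v+\sigma_v:v\in f\},\qquad f\in\mathcal N,\quad a\in\operatorname{supp}X_f,\quad \sigma\in S^f.$$
The number of deleted sets is at most $s^kN^k\sum_{f\in\mathcal N}\rho(f)$.

Given $\mathcal K$, it remains to find an outcome of $X$ and distinct points $y_v\in X_v+S$ satisfying conclusion (1). Conclusion (2) will then hold by the definition of $G$.

*Candidate sets.* Put $\theta=n^{-1/(100(d+2))}$, and take $\mathcal C$ from Lemma 9 with $D=2^d$. For a face $f$, regard $x_f$ as the partial tuple with $x_v$ in position $\kappa(v)$. This makes sense because $\kappa$ is injective on faces.

Order $V(H)$ so that each $w$ has a set $V_w$ of at most $d$ earlier neighbours in the skeleton. Put
$$\mathcal F_w=\{f\subseteq V_w:\ f\cup\{w\}\text{ is a face}\}.$$
For $x\in\Omega^{V_w}$, let $T_w(x)$ be the set of $y$ such that, for every $f\in\mathcal F_w$, inserting $y$ in position $\kappa(w)$ of $x_f$ gives a member of $\mathcal C$. By Lemma 9,
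$$x_f\in\mathcal C\text{ for all }f\in\mathcal F_w\quad\Longrightarrow\quad|T_w(x)|\ge\theta N.\tag{2}$$

Call $(x,a)$ *bad for $w$* if
$$\left|\frac{|T_w(x)\cap(a+S)|}{s}-\frac{|T_w(x)|}{N}\right|>\frac\theta2.$$
The indicator function of $T_w(x)$ has the product form in (B$_{k-1}$). Also, $(X_f,X_w)$ is uniform for each $f\in\mathcal F_w$, and
$$\varepsilon_{k-1}=(4m/s)^{2^{2-k}}=O(n^{-1.02}\log n).$$
So if $Y$ is obtained from $X$ by adding independent uniform noise from $S$, Lemma 8 and Markov's inequality give
$$\Pr\big[(Y_{V_w},X_w)\text{ is bad for }w\big]=O(\theta^{-2}n^{-1.02}\log n).\tag{3}$$

*The embedding.* Sample $X$, and process the vertices in order. At vertex $w$, consider the points of $T_w(y_{V_w})\cap(X_w+S)$ that have not been used. If there are at least $\theta s/4$ of them, choose $y_w$ uniformly among them. Otherwise, declare a *failure*, choose $y_w$ uniformly from $X_w+S$, and continue.

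Conditional on $X$ and all earlier choices, each point of $X_w+S$ is chosen with probability at most $4/(\theta s)$. It follows that the law of $(X,y_{V_w})$ is pointwise at most $(4/\theta)^d$ times the law of $(X,Y_{V_w})$. By (3), the probability that $(y_{V_w},X_w)$ is bad for some $w$ is
$$O\big(n\,\theta^{-d-2}\,n^{-1.02}\log n\big)=O(n^{-0.01}\log n)<1.$$

Fix an outcome with no bad pair. We show by induction that no failure occurs, and that $y_f\in\mathcal C$ for every face $f$ whose vertices have all been processed. Initially this holds because the empty tuple belongs to $\mathcal C$.

At step $w$, the induction hypothesis and (2) give $|T_w(y_{V_w})|\ge\theta N$. Since $(y_{V_w},X_w)$ is not bad, at least
$$\theta s/2-n\ge\theta s/4$$
unused candidates lie in $X_w+S$. Here we used $\theta s\ge n^{1.01}$. So there is no failure, and $y_w\in T_w(y_{V_w})$. This gives the induction claim for every face whose last vertex is $w$.

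The points $y_v$ are therefore distinct, and Lemma 9(1) gives conclusion (1). ∎

## 4. Proofs of Theorems 1 and 2

*Proof of Theorem 2.* Take the encoding from Proposition 6. It has $N=2^{4t}\le16n^{109.6}\le n^{110}$. In the bounded-degree case it has $N\le16n^{35.6}\le n^{36}$. In both cases $N\ge2s^2$, where $s=\lceil n^{1.02}\rceil$.

Apply Proposition 7 with $k=2$, a proper $\chi$-colouring $\kappa$ of $H$, and $\mathcal N$ the set of all non-edges of $H$. The resulting graph $G$ has
$$O(n^{2.04}\,n^{-2.06}N^2)=o(N^2)$$
non-edges.

Given a subgraph $F\subseteq G$ with at least $\delta N^\chi$ copies of $K_\chi$, let $\mathcal K$ be the set of its ordered $\chi$-cliques. The injection from Proposition 7 sends edges of $H$ to edges of $F$, and non-edges of $H$ to non-edges of $G$. ∎

*Proof of Theorem 1.* The graph $H$ is $\chi$-colourable for $\chi=d+1$. Let $R$ be the $q$-colour Ramsey number of $K_\chi$. Take $G$ from Theorem 2 with $\delta=1/(2^{R+1}q\,\chi!)$, and consider any $q$-colouring of its edges.

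With probability at least $1/2$, a uniformly random $R$-tuple of vertices forms an $R$-clique of $G$, and so contains a monochromatic $K_\chi$. Hence some fixed set of $\chi$ positions forms a clique of some fixed colour with probability at least $1/(2^{R+1}q)$. That colour contains at least $\delta N^\chi$ copies of $K_\chi$. By Theorem 2, it contains a copy of $H$ that is induced in $G$. ∎

## 5. Hypergraphs

Let $H$ be as in Theorem 3. We may assume $d\ge k$. Put $\chi=d+1$ and $D=2^d$. Fix a proper colouring $\kappa:V(H)\to[\chi]$ of the skeleton, and an ordering in which each vertex has at most $d$ earlier neighbours. A set is *rainbow* if $\kappa$ is injective on it. Let $\mathcal N$ be the family of rainbow $k$-sets that are not edges.

**Proposition 10.** *There is $C_k=k^{O(k)}$ such that, for sufficiently large $n$, the hypergraph $H$ has an encoding with $2s^2\le N\le n^{C_k}$ and $s^k\sum_{f\in\mathcal N}\rho(f)=o(1)$.*

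We first attach strings to sequences of vertices. Choose uniform strings $b_v\in\{0,1\}^t$ and uniform permutations $\tau_{v,i}$ of $[t]$, for $v\in V(H)$ and $2\le i\le k-1$, all independently. For a sequence $p=(v_1,\dots,v_i)$ with $1\le i\le k-1$, put
$$b_p=b_{v_1}\circ\tau_{v_2,2}\circ\dots\circ\tau_{v_i,i}.$$
For a set $\mathcal Q$ of sequences, write $b_{\mathcal Q}=(b_r)_{r\in\mathcal Q}$. The next lemma says that one of these strings behaves almost as if it were independent of any $D$ others.

**Lemma 11.** *Let $\mathcal Q$ be a set of at most $D$ sequences of length $i$, and let $p\notin\mathcal Q$ have length $i$. Suppose $F\ge0$ satisfies $2^{-t}\sum_bF(b,\mathbf b)\le1$ for every $\mathbf b$. Then*
$$\mathbb E\,F(b_p,b_{\mathcal Q})\le(t+1)^{(i-1)2^D}.$$

*Proof.* We use induction on $i$. The case $i=1$ follows from independence.

For $i>1$, write $p=(p',v)$ and $\tau=\tau_{v,i}$, and let $\mathcal Q'=\{r:(r,v)\in\mathcal Q\}$. Then $p'\notin\mathcal Q'$. Let $\operatorname{orb}(b,\mathbf b)$ be the number of strings that have the same number of ones as $b$ in each cell of $\mathcal P(\mathbf b)$.

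Condition on all random choices except $\tau$, and also on the strings $b_r\circ\tau$ for $r\in\mathcal Q'$. This determines $b_{\mathcal Q}$. The conditional law of $\tau$ is that of $\pi\circ\tau_0$, where $\tau_0$ is fixed and $\pi$ is uniform among the permutations preserving each cell of $\mathcal P(b_{\mathcal Q'})$. So $b_p=b_{p'}\circ\tau$ is conditionally uniform on a set of $\operatorname{orb}(b_{p'},b_{\mathcal Q'})$ strings. Therefore
$$\mathbb E\,F(b_p,b_{\mathcal Q})\le\mathbb E\,\frac{2^t}{\operatorname{orb}(b_{p'},b_{\mathcal Q'})}.$$
For fixed $\mathbf b$, the average of $2^t/\operatorname{orb}(b,\mathbf b)$ over $b$ is the number of possible lists of numbers of ones in the cells. This is at most $(t+1)^{2^D}$. Now apply the induction hypothesis. ∎

*Proof of Proposition 10.* Put
$$M=2^k(k+1)!,\qquad g=k^{\chi-k},\qquad t=\Big\lceil\frac{24M\log_2n}{g}\Big\rceil,\qquad \ell=gt=24M\log_2n+O(1).$$

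**Step 1: intersections that detect edges.** For each vertex $u$, let $\mathcal Q_u$ consist of the sequences $(v_1,\dots,v_{k-1})$ such that $v_1<\dots<v_{k-1}<u$ and $\{v_1,\dots,v_{k-1},u\}$ is an edge. Then $|\mathcal Q_u|\le D$. Put $\mathcal P_u=\mathcal P(b_{\mathcal Q_u})$.

View elements of $\Gamma$ as functions $[t]\to\mathbb F_2^2$, so that $B(b)\circ\tau=B(b\circ\tau)$. For $i\in[k]$, let $L_{v,i}$ be the subspace of all $(x_1,\dots,x_{k-1})\in\Gamma^{k-1}$ satisfying
$$\begin{cases}x_1\in B(b_v)&\text{if }i=1,\\ x_i=x_{i-1}\circ\tau_{v,i}&\text{if }1<i<k,\\ x_{k-1}\in A(\mathcal P_v)&\text{if }i=k.\end{cases}$$
For distinct $v_1,\dots,v_k$ and $p=(v_1,\dots,v_{k-1})$, we then have
$$c:=\dim\bigcap_{i=1}^kL_{v_i,i}=c(\mathcal P_{v_k},b_p).$$
If $(v_1,\dots,v_k)$ is an edge listed in increasing order, then $p\in\mathcal Q_{v_k}$, so $c=0$. Otherwise $p\notin\mathcal Q_{v_k}$. In that case Lemmas 5 and 11 give, for $|\eta|\le1$,
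$$\mathbb E\,e^{\eta(c-t/4)}\le t^{O(1)}\cosh(\eta/4)^t\le t^{O(1)}e^{\eta^2t/32}.\tag{4}$$

**Step 2: turning intersections into relations.** Identify $\Gamma^{k-1}$, as an $\mathbb F_2$-space, with the field $\mathbb F$ of the same order. Choose distinct $\alpha_1,\dots,\alpha_\chi\in\mathbb F$, and put
$$\pi_v=(1,\alpha_{\kappa(v)},\dots,\alpha_{\kappa(v)}^{k-1})\in\mathbb F^k.$$
The vectors $\pi_v$ on a rainbow $k$-set are linearly independent. Choose $\epsilon_1,\dots,\epsilon_k\in\mathbb F^{k-1}$ whose only linear dependence, up to scaling, is $\sum_i\epsilon_i=0$. All tensor products below are over $\mathbb F$.

Fix a map $\omega:[\chi]\to[k]$, and call $i=\omega(\kappa(v))$ the *role* of $v$. Let $\mathcal T_v$ consist of the tensors in
$$(\mathbb F^k)^{\otimes(i-1)}\otimes\pi_v\otimes(\mathbb F^k)^{\otimes(k-i)}$$
whose $(1,\dots,1)$ entry lies in $L_{v,i}$. Put $W_v^\omega=\{\xi\otimes\epsilon_i:\xi\in\mathcal T_v\}$. This is an $\mathbb F_2$-space of dimension at most $2k^kt$.

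A relation on a rainbow $k$-set $f$ is a choice of $\xi_v\in\mathcal T_v$, $v\in f$, such that the sum of the $\xi_v$ of role $i$ is the same for all $i\in[k]$. There are two cases.

* If some role is missing from $f$, all these sums are zero. Linear independence of the $\pi_v$ then forces every $\xi_v$ to be zero.
* Otherwise $f=\{v_1,\dots,v_k\}$, where $v_i$ has role $i$. All the $\xi_{v_i}$ are then equal, and so they equal $x\,\pi_{v_1}\otimes\dots\otimes\pi_{v_k}$ for some $x\in\mathbb F$. The $(1,\dots,1)$ entry of this tensor is $x$. So the relation space is isomorphic to $\bigcap_iL_{v_i,i}$.

**Step 3: using all assignments of roles.** Perform Steps 1 and 2 independently for each of the $k^\chi$ maps $\omega$, and put $W_v=\bigoplus_\omega W_v^\omega$. Then
$$\dim W_v\le m:=2k^{2k}\ell.$$

Let $f$ be a rainbow $k$-set. Each ordering of $f$ arises from exactly $g$ maps $\omega$. Thus $\dim\operatorname{Rel}(f)$ is a sum of $k!\,g$ independent variables from Step 1. If $f$ is an edge, $g$ of them are identically zero and the others satisfy (4). If $f$ is a non-edge, they all satisfy (4).

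Put $z_f=(k!-1)\ell/4$ for edges and $z_f=k!\,\ell/4$ for non-edges. Markov's inequality and (4), with $\eta=\pm1/k!$, give
$$\Pr\big[|\dim\operatorname{Rel}(f)-z_f|>\ell/12\big]\le t^{O(1)}\exp\Big(\frac{\ell}{32\,k!}-\frac{\ell}{12\,k!}\Big)\le t^{O(1)}n^{-M/k!}=o(n^{-k}).$$
So there is an outcome in which
$$\dim\operatorname{Rel}(e)\le\frac{k!\,\ell}4-\frac\ell6\quad(e\in E(H)),\qquad \dim\operatorname{Rel}(f)\ge\frac{k!\,\ell}4-\frac\ell{12}\quad(f\in\mathcal N).$$

Lemma 4 now gives an encoding in $\mathbb F_2^m$ with $\rho(f)\le2n^k2^{-\ell/12}\le2n^{k-2M}$ for all $f\in\mathcal N$. Hence
$$s^k\sum_{f\in\mathcal N}\rho(f)=O\big(n^{1.02k2^{k-2}+2k-2M}\big)=o(1).$$
Finally, $N=2^m=\Theta(n^{48Mk^{2k}})$. So $N\ge2s^2$, and we may take $C_k=49Mk^{2k}$. ∎

*Proof of Theorem 3.* Let $R$ be the $q$-colour Ramsey number of the complete $k$-graph on $\chi$ vertices, and put $\delta=1/(2^{R+1}q(2R)^\chi)$. Propositions 7 and 10 give a $k$-graph $G$ on $\Omega$, with $N\le n^{C_k}$ vertices and $o(N^k)$ non-edges.

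Partition $\Omega$ into $R$ parts whose sizes differ by at most one. Let $G'$ consist of the edges of $G$ that meet each part at most once. Consider any $q$-colouring of $G'$.

Choose one uniformly random point from each part. With probability $1-o(1)$ these points span a complete $k$-graph, and so contain a monochromatic clique of order $\chi$. By averaging, there are a colour and $\chi$ parts, say $\Omega_1,\dots,\Omega_\chi$, such that the set $\mathcal K\subseteq\Omega_1\times\dots\times\Omega_\chi$ of cliques of that colour has size at least $\delta N^\chi$.

Take the injection $v\mapsto y_v$ from Proposition 7. It maps every edge of $H$ to an edge of the chosen colour, and every rainbow non-edge to a non-edge. Since singletons are faces, $y_v\in\Omega_{\kappa(v)}$ for every $v$. The image of a non-rainbow $k$-set therefore has two points in one part, and is also a non-edge of $G'$. We have found a monochromatic induced copy of $H$ in $G'$. ∎
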